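# Optimal bounds on the local distinguishability of collapse and no-collapse quantum mechanics

Claude

*Autonomous unpublished manuscript*

## Abstract

We study an arbitrary unitary interaction of a $d$-level system with $n$ fragments of its environment and prove that (i) what the individual fragments receive is reproduced by one common collapse of the system, up to diamond-norm errors whose *sum* is $O(d^2)$, whatever the number and size of the fragments; (ii) for a given entangled state, the corresponding sum of trace-norm errors is $O(d)$; (iii) both sum rules extend to overlapping groups of $r$ fragments, with bounds $O(d^2r)$ and $O(dr)$; (iv) all these bounds are optimal up to a universal constant. In particular, at most $O(d^2/\epsilon)$ fragments can individually reveal a departure $\epsilon$ from collapse, compared with the previous bound $O(d^4\log d/\epsilon^2)$. Likewise, every $n$-extendible state lies within $O(d/n)$ of a separable state, where $d$ is the dimension of the system that is not extended.

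## I. Introduction

Collapse was introduced into quantum theory to account for the definite records that measurements leave behind. Decoherence theory later showed how entanglement with an environment can imitate it [1]. Quantum Darwinism added that observers learn about a system by intercepting small fragments of that environment [2].

On this basis, and from an analysis of interference experiments, Schlosshauer [3] argued that quantum mechanics without collapse is empirically consistent. An essential part of his case is that unitary evolution *appears* to local observers as a collapse. In Ref. [3] this rests on particular models and on a schematic account of perception. Two questions arise. Does it hold for every interaction? And how accurately?

Brandão, Piani, and Horodecki [4] answered the first question. For any dynamics, most fragments receive approximately the result of one fixed measurement, with an error of order $n^{-1/3}$. This was extended to infinite dimensions in Refs. [5,6]. Reference [6] also raised the question of the optimal rate and gave a lower bound of order $1/n$ for a bosonic loss channel. Qi and Ranard [7] showed that accuracy $\epsilon$ holds for all groups of $r$ fragments outside an excluded set whose size does not depend on $n$. With the norm inequality of Corrêa, Lami, and Palazuelos [8], that size is $O(d^4r\log d/\epsilon^2)$. To our knowledge this is the best previous bound for fragments of unrestricted dimension.

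Rates of order $1/n$ are known for permutation-symmetric environments, but their constants grow with the dimension of the fragments [9,10]. Jeronimo, Wu, and Xu [11] recently obtained optimal de Finetti theorems for exchangeable states. For one system facing $n$ fragments of unrestricted dimension, their trace-norm bound is $O(d/\sqrt n)$.

Our aim is to answer the second question. We show that the total error does not grow with $n$ at all, and we determine its order of magnitude.

Section II states the results. Section III proves the inequality for ground-state energies on which they rest, and Sec. IV derives them from it. Section V gives the matching lower bounds. Section VI returns to their physical meaning and limitations.

## II. Apparent collapse in unitary dynamics: Results and implications

### A. Measuring the departure from collapse

Let the system $A$ have dimension $d\ge2$, and let $B=B_1\cdots B_n$ consist of fragments of arbitrary finite dimensions. If $A$ is initially uncorrelated with its surroundings, any joint unitary evolution defines a quantum channel $\Lambda$ from $A$ to $B$. A *region* $R$ is a nonempty set of fragments, and $\Lambda_R$ is the channel obtained by tracing out all other fragments.

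In a collapse description, one measurement $\{M_\alpha\}$, with $M_\alpha\ge0$ and $\sum_\alpha M_\alpha=1$, acts on $A$. Each region then receives a state that depends only on the outcome:

$$
\mathcal E_R(\,\cdot\,)=\sum_\alpha \mathrm{Tr}(M_\alpha\,\cdot\,)\,\tau_{R\alpha}. \tag{1}
$$

The measurement must be the same for all regions. Following Ref. [4], we quantify the departure from collapse by the diamond norm $\|\Lambda_R-\mathcal E_R\|_\diamond$. This is the largest trace norm of the difference of the outputs, over all inputs, including those entangled with a reference system.

There is a static counterpart for a state $\rho$ of $AB$. An *ensemble for* $\rho_A$ is a finite decomposition $\rho_A=\sum_\alpha p_\alpha|x_\alpha\rangle\langle x_\alpha|$ into pure states. We compare $\rho_{AR}$ with

$$
\sigma_{AR}=\sum_\alpha p_\alpha|x_\alpha\rangle\langle x_\alpha|\otimes\tau_{R\alpha}, \tag{2}
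$$

again using the same ensemble for all regions.

### B. The sum rule

Throughout, $C=3\times10^4$. We have not tried to optimize this number.

**Theorem 1.** *Let $r\ge1$.*

*(a) For every state $\rho$ of $AB$ there are an ensemble for $\rho_A$, states $\tau_{R\alpha}$, and numbers $u_j\ge0$ such that, for all regions with $|R|\le r$,*

$$
\|\rho_{AR}-\sigma_{AR}\|_1\le\sum_{j\in R}u_j,\qquad \sum_{j=1}^n u_j\le Cdr. \tag{3}
$$

*(b) For every channel $\Lambda$ there are a measurement $\{M_\alpha\}$, states $\tau_{R\alpha}$, and numbers $u_j\ge0$ such that, for all regions with $|R|\le r$,*

$$
\|\Lambda_R-\mathcal E_R\|_\diamond\le\sum_{j\in R}u_j,\qquad \sum_{j=1}^n u_j\le Cd^2r. \tag{4}
$$

For $r=1$, Eq. (4) reads

$$
\sum_{j=1}^n\|\Lambda_j-\mathcal E_j\|_\diamond\le Cd^2. \tag{5}
$$

The $\mathcal E_j$ are then the marginals of a single collapse channel, which prepares $\bigotimes_j\tau_{j\alpha}$ upon outcome $\alpha$.

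If all the states $\rho_{AB_j}$ coincide, their common value is called $n$-extendible. Choosing the smallest $u_j$ in Eq. (3) shows that such a state is within $Cd/n$ of a separable state with the same marginal on $A$.

In the formulation of Qi and Ranard we obtain the following.

**Theorem 2.** *There is a universal constant $C'$ with the following property. For every channel, every $r$, and every $0<\epsilon\le2$, there are channels of the form (1) and a set $Q$ of fragments with*

$$
|Q|\le\min\{Cd^2r^2/\epsilon,\;C'd^3r/\epsilon^2\}, \tag{6}
$$

*such that $\|\Lambda_R-\mathcal E_R\|_\diamond\le\epsilon$ for all $R$ disjoint from $Q$ with $|R|\le r$.*

The sum rules cannot be improved by more than a constant factor.

**Theorem 3.** *For all $d\ge2$ and $r\ge1$, there is a state for which the first inequality in Eq. (3) forces $\sum_ju_j\ge(r+1)(d-1)/2$. There is also a channel for which the first inequality in Eq. (4) forces $\sum_ju_j\ge(r+1)\lfloor d/2\rfloor^2/4$.*

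### C. Comparison with earlier bounds

Table I compares bounds that are independent of the dimensions of the fragments. The lower bounds quoted in it are proved in Sec. V.

| Quantity | Previous bound | This paper |
|---|---|---|
| Sum of single-fragment diamond errors | grows with $n$ [4,7,8] | $O(d^2)$, optimal |
| Excluded fragments, $r=1$ | $O(d^4\log d/\epsilon^2)$ [7,8] | $O(d^2/\epsilon)$, optimal for $\epsilon<1/d$ |
| Excluded fragments, any $r$ | $O(d^4r\log d/\epsilon^2)$ [7,8] | Eq. (6) |
| Trace-norm distance of an $n$-extendible state from separability | $O(d/\sqrt n)$ [11] | $O(d/n)$, optimal for $n\ge d-1$ |

*Table I. Worst-case departures from a collapse description.*

For weaker norms, which restrict the observers' tests, bounds with a milder dependence on $d$ are available [7,12]. Our results do not supersede those.

## III. Ground-state energy of a system coupled to many fragments

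### A. The energy inequality

For an operator $O$ on $AB$ and vectors $y,y'\in\mathbb C^d$, let $O[y,y']=\langle y|O|y'\rangle$, which is an operator on $B$. We abbreviate $O[y]=O[y,y]$. The letters $a,b$ denote basis vectors of $A$, and $O_{ab}=O[a,b]$. Identity factors are suppressed.

We call a finite sum

$$
W=Y+\sum_\nu w_\nu W_\nu \tag{7}
$$

*$(r,L)$-admissible* if three conditions hold:

1. $Y$ is a Hermitian operator on $A$, of any norm. Each $W_\nu$ is Hermitian, has $\|W_\nu\|\le1$, and acts on $A$ and a region $R_\nu$ with $|R_\nu|\le r$.
2. The weights are nonnegative, and $\sum_{\nu:\,j\in R_\nu}w_\nu\le L$ for each fragment $j$.
3. If $\lambda_\nu(y)$ is the lowest eigenvalue of $W_\nu[y]$, then

$$
Y[y]+\sum_\nu w_\nu\lambda_\nu(y)\ge0\qquad\text{for all }y\in\mathbb C^d. \tag{8}
$$

By Eq. (8), no state in which $A$ is unentangled with $B$ has negative energy. The next result limits what entanglement can gain.

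**Theorem 4.** *Every $(r,L)$-admissible $W$ satisfies $W\ge-CdrL$.*

The statement resembles the sharp Gårding inequality for matrix symbols [13]. The filter used in its proof is a noncommutative relative of exponential weighting in statistics [14], and Eq. (14) is a curvature identity of Bochner–Kodaira–Nakano type [15]. We also use two standard devices: counting clusters by spanning trees, and bounding an optimal constant by a fraction of itself.

Fix the Hilbert spaces. Let $\Gamma\ge0$ be the least number such that $W\ge-\Gamma rL$ for all $r$, all $L$, and all $(r,L)$-admissible $W$. This number is finite. Indeed, for a unit vector $\varphi$ of $B$, the operator $\langle\varphi|W|\varphi\rangle$ on $A$ is nonnegative by Eq. (8), and it differs from $W$ in norm by at most $2\sum_\nu w_\nu\le2nL$.

Now take an admissible $W$, rescaled so that $rL=1$. Let $\Psi$ be a normalized ground state, with $W\Psi=-\delta\Psi$. We may assume $\delta>0$. We shall prove that $\delta\le O(d)+0.47\,\Gamma$.

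### B. Filtering the ground state

Set $\beta=1/3000$. For $x$ in the open unit ball of $\mathbb C^d$, define

$$
G(x)=\omega(x)\,\mathrm e^{-\beta W[x]},\qquad \omega(x)=(1-|x|^2)^{d+1},\qquad \Psi_x=G(x)^{1/2}\Psi .
$$

For an operator-valued function $F$, put

$$
\langle\!\langle F\rangle\!\rangle=\frac{\int\langle\Psi_x|F(x)|\Psi_x\rangle\,dx}{\int\|\Psi_x\|^2\,dx}.
$$

We need three facts about this average.

#### 1. Radial estimates

Write $x=\sqrt q\,\hat x$ with $|\hat x|=1$. Along a ray, the weight is proportional to $q^{d-1}(1-q)^{d+1}g(q)\,dq$, where $g(q)=\langle\Psi|\mathrm e^{-\beta qW[\hat x]}|\Psi\rangle$. Inserting $\beta W[x]$ replaces $g$ by $-qg'$. Integration by parts gives

$$
-\int_0^1 q^d(1-q)^{d+1}g'\,dq\le d\int_0^1q^{d-1}(1-q)^{d+1}g\,dq,
$$

and therefore

$$
\langle\!\langle W[x]\rangle\!\rangle\le d/\beta. \tag{9}
$$

Equation (8) implies $W[\hat x]\ge0$, so $g$ is nonincreasing. By Chebyshev's integral inequality, the mean of the increasing function $\kappa=(d+1)/(1-q)^2$ is at most its mean for constant $g$. Evaluating the beta integrals, we find

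$$
\langle\!\langle\kappa\rangle\!\rangle\le(d+1)\frac{\int_0^1q^{d-1}(1-q)^{d-1}dq}{\int_0^1q^{d-1}(1-q)^{d+1}dq}=4d+2\le5d. \tag{10}
$$

#### 2. The eigenvalue equation

For any operator $O$, write $O(s)=\mathrm e^{-s\beta W[x]}\,O\,\mathrm e^{s\beta W[x]}$. Then

$$
\langle\Psi_x|W(\tfrac12)|\Psi_x\rangle=\langle\Psi|GW|\Psi\rangle=-\delta\|\Psi_x\|^2 .
$$

Taking the real part yields

$$
\langle\!\langle W+U\rangle\!\rangle=-\delta,\qquad U=\tfrac12\left[W(\tfrac12)+W(-\tfrac12)\right]-W. \tag{11}
$$

#### 3. A second-derivative identity

Let $\ell_a=W[a,x]$, $\partial_b=\partial/\partial x_b$, and $\bar\partial_a=\partial/\partial\bar x_a$. Then

$$
\bar\partial_aW[x]=\ell_a,\qquad \partial_bW[x]=\ell_b^\dagger,\qquad \bar\partial_a\partial_bW[x]=W_{ab}.
$$

Below, $s$ and $t$ range over $[-\frac12,\frac12]$, and $\ell_b^\dagger(s)$ means $(\ell_b^\dagger)(s)$. For $E=\mathrm e^{-\beta W[x]}$, Duhamel's expansion gives

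$$
\begin{aligned}
E^{-1/2}(\bar\partial_aE)E^{-1/2}&=-\beta\int\ell_a(s)\,ds,\\
E^{-1/2}(\bar\partial_a\partial_bE)E^{-1/2}&=-\beta\int W_{ab}(s)\,ds
+\beta^2\iint_{s<t}\big(\ell_a(s)\ell_b^\dagger(t)+\ell_b^\dagger(s)\ell_a(t)\big)\,ds\,dt .
\end{aligned} \tag{12}
$$

The double integral equals

$$
\Big(\int\ell_a(s)\,ds\Big)\Big(\int\ell_b(s)\,ds\Big)^{\dagger}+\iint_{s<t}[\ell_b^\dagger(s),\ell_a(t)]\,ds\,dt .
$$

Define $N_a=\bar\partial_a\ln\omega-\beta\int\ell_a(s)\,ds$, and define the operator $V$ on $AB$ by

$$
V_{ab}=\int\big(W_{ab}(s)-W_{ab}\big)\,ds-\beta\iint_{s<t}[\ell_b^\dagger(s),\ell_a(t)]\,ds\,dt. \tag{13}
$$

The product rule then yields

$$
G^{-1/2}(\bar\partial_a\partial_bG)G^{-1/2}=\bar\partial_a\partial_b\ln\omega+N_aN_b^\dagger-\beta(W+V)_{ab}. \tag{14}
$$

In particular, $V$ is Hermitian.

The block matrix $(N_aN_b^\dagger)$ is nonnegative. Moreover,

$$
\big(\bar\partial_a\partial_b\ln\omega\big)_{ab}=-(d+1)\left[\frac1{1-q}+\frac{|x\rangle\langle x|}{(1-q)^2}\right]\ge-\kappa .
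$$

Extended by zero outside the ball, $G$ is twice continuously differentiable, because $d+1\ge3$. Hence $\int\bar\partial_a\partial_bG\,dx=0$, so the left side of Eq. (14), regarded as an operator on $AB$, has average zero. With Eq. (10), we obtain

$$
\langle\!\langle W+V\rangle\!\rangle\ge-5d/\beta. \tag{15}
$$

If $U$ and $V$ vanished, Eqs. (11) and (15) would complete the proof. Their norms can grow with $n$, however. We shall instead bound them in terms of $W$ itself.

### C. Structure of the corrections

Fix $x$, and expand $U=\sum_{k\ge1}\beta^kU_k$ and $V=\sum_{k\ge1}\beta^kV_k$. Let $T_k$ denote either of the Hermitian operators $U_k$ and $V_k$.

By Eqs. (11) and (13), $(T_k)_{ab}$ is a linear combination of nested commutators of $k+1$ factors. These factors are either $W_{ab}$ and $k$ copies of $W[x]$, or else $\ell_a$, $\ell_b^\dagger$, and $k-1$ copies of $W[x]$. The absolute values of the coefficients sum to at most

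$$
\frac{2^{-k}}{k!}+\iint_{s<t}\frac{(|s|+|t|)^{k-1}}{(k-1)!}\,ds\,dt\le\frac1{(k-1)!}.
$$

Insert Eq. (7) into each factor. The contributions of $Y$ are scalars on $B$ and drop out of the commutators. Thus

$$
T_k=\frac1{(k-1)!}\sum_{\boldsymbol\nu}w_{\boldsymbol\nu}T_{\boldsymbol\nu},\qquad \boldsymbol\nu=(\nu_0,\dots,\nu_k),\qquad w_{\boldsymbol\nu}=\prod_{i=0}^kw_{\nu_i}. \tag{16}
$$

Here $T_{\boldsymbol\nu}$ is a combination, with total absolute coefficient at most one, of nested commutators whose $i$th factor is formed from $W_{\nu_i}$. We replace each $T_{\boldsymbol\nu}$ by its Hermitian part, which leaves the sum unchanged. These operators have three properties.

#### 1. Locality

The operator $T_{\boldsymbol\nu}$ acts on $A$ and $\bigcup_iR_{\nu_i}$. Join two positions $i,i'$ when their regions intersect. If the resulting graph is disconnected, the factors split into two mutually commuting classes and every nested commutator vanishes. From now on we sum only over connected tuples.

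The terms whose regions meet a given $R_\nu$ have total weight at most $rL=1$. A connected graph on $k+1$ positions contains one of the $(k+1)^{k-1}$ labeled trees. Root such a tree at position $i$ and sum successively over its leaves. This gives

$$
\sum_{\boldsymbol\nu:\ \nu_i=\nu}w_{\boldsymbol\nu}\le(k+1)^{k-1}w_\nu\qquad\text{for each }i\text{ and }\nu. \tag{17}
$$

#### 2. Norm

Each nested commutator expands into $2^k$ signed products. We claim that each product, regarded as a block matrix in $a,b$, has norm at most one.

Products of the factors $W_\nu[x]$ are contractions on $B$. Removing those at the two ends leaves one of

$$
(W_\nu)_{ab},\qquad W_\nu[a,x]\,P\,W_{\nu'}[x,b],\qquad W_{\nu'}[x,b]\,P\,W_\nu[a,x],
$$

with $\|P\|\le1$. The first two are the blocks of the contractions $W_\nu$ and $W_\nu(|x\rangle\langle x|\otimes P)W_{\nu'}$. For the third, take vectors $\xi=\sum_a|a\rangle\xi_a$ and $\zeta=\sum_b|b\rangle\zeta_b$. The Cauchy–Schwarz inequality bounds the matrix element between them by

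$$
\Big(\sum_{a,b}\|W_{\nu'}[b,x]\xi_a\|^2\Big)^{1/2}\Big(\sum_{a,b}\|W_\nu[a,x]\zeta_b\|^2\Big)^{1/2}\le\|\xi\|\,\|\zeta\| .
$$

This proves the claim, and so

$$
\|T_{\boldsymbol\nu}\|\le2^k. \tag{18}
$$

#### 3. Expectation in unentangled states

Let $v$ and $\varphi$ be unit vectors of $A$ and $B$. Put $\Pi=1-|\varphi\rangle\langle\varphi|$ and

$$
\Delta_\nu^2=\sum_{y,y'\in\{v,x\}}\big\|\Pi\,W_\nu[y,y']\,\varphi\big\|^2 .
$$

Each product occurring in $T_{\boldsymbol\nu}[v]$ has the form $O_0\cdots O_k$. Every factor is one of the contractions $W_{\nu_i}[y,y']$ with $y,y'\in\{v,x\}$, and so is its adjoint.

In $\langle\varphi|O_0\cdots O_k|\varphi\rangle$, insert $|\varphi\rangle\langle\varphi|+\Pi$ between consecutive factors. The term containing no $\Pi$ is the product of the individual expectations. It does not depend on the order of the factors, so it cancels in a commutator.

Group the other terms by the first and last occurrence of $\Pi$. If these lie just after $O_i$ and just before $O_{i'}$, the group has modulus at most $\|\Pi O_i^\dagger\varphi\|\,\|\Pi O_{i'}\varphi\|$. Consequently,

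$$
\big|\langle\varphi|T_{\boldsymbol\nu}[v]|\varphi\rangle\big|\le2^k\sum_{i<i'}\Delta_{\nu_i}\Delta_{\nu_{i'}}\le k2^{k-1}\sum_{i=0}^k\Delta_{\nu_i}^2. \tag{19}
$$

### D. Absorbing the corrections

The fluctuations $\Delta_\nu$ cost energy. Since $0\le W_\nu[y]-\lambda_\nu(y)\le2|y|^2$, we have

$$
\|\Pi W_\nu[y]\varphi\|^2\le\big\|\big(W_\nu[y]-\lambda_\nu(y)\big)\varphi\big\|^2\le2|y|^2\big(\langle\varphi|W_\nu[y]|\varphi\rangle-\lambda_\nu(y)\big). \tag{20}
$$

We apply this to $y=v$, to $y=x$, and to $y_\vartheta=v+\mathrm e^{\mathrm i\vartheta}x$, for which $|y_\vartheta|^2\le4$. Let an overline denote the average over the phase $\vartheta$. Then

$$
\overline{W_\nu[y_\vartheta]}=W_\nu[v]+W_\nu[x],\qquad 
\overline{\|\Pi W_\nu[y_\vartheta]\varphi\|^2}\ge\|\Pi W_\nu[v,x]\varphi\|^2+\|\Pi W_\nu[x,v]\varphi\|^2 .
$$

Define

$$
S_\nu=W_\nu+W_\nu[x],\qquad \mu_\nu(v)=\tfrac12\Big(\lambda_\nu(v)+\lambda_\nu(x)+\overline{\lambda_\nu(y_\vartheta)}\Big).
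$$

The three instances of Eq. (20) combine to give

$$
\langle\varphi|S_\nu[v]|\varphi\rangle\ge\mu_\nu(v)+\Delta_\nu^2/16. \tag{21}
$$

The same three instances of Eq. (8) give

$$
Y[v]+Y[x]+\sum_\nu w_\nu\mu_\nu(v)\ge0. \tag{22}
$$

For either choice of sign, set

$$
K_{\boldsymbol\nu}=\sum_{i=0}^kS_{\nu_i}\pm\frac{T_{\boldsymbol\nu}}{8k2^k}.
$$

Equations (18), (19), and (21) show that

$$
\|K_{\boldsymbol\nu}\|\le2k+3,\qquad K_{\boldsymbol\nu}[v]\ge\sum_{i=0}^k\mu_{\nu_i}(v). \tag{23}
$$

By Eq. (17), the total coefficient of $S_\nu$ in $(k+1)^{-k}\sum_{\boldsymbol\nu}w_{\boldsymbol\nu}K_{\boldsymbol\nu}$ is at most $w_\nu$. Call it $w_\nu-w'_\nu$, with $0\le w'_\nu\le w_\nu$, and consider the new Hamiltonian

$$
\widetilde W=Y+Y[x]+\sum_{\boldsymbol\nu}\frac{w_{\boldsymbol\nu}}{(k+1)^k}K_{\boldsymbol\nu}+\sum_\nu w'_\nu S_\nu
=W+W[x]\pm\frac{T_k}{c_k}, \tag{24}
$$

where

$$
c_k=\frac{8k2^k(k+1)^k}{(k-1)!}\le8k^2(2\mathrm e)^k .
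$$

With the normalized terms $K_{\boldsymbol\nu}/(2k+3)$ and $S_\nu/2$, this Hamiltonian is again admissible:

1. Each term acts on $A$ and at most $(k+1)r$ fragments.
2. By Eq. (17), the tuples touching a given fragment have total weight at most $(k+1)^kL$. The weight on that fragment is therefore at most $(2k+3)L+2L=(2k+5)L$.
3. Equations (21)–(23) give condition (8) for unit vectors, and hence for all vectors by homogeneity.

The definition of $\Gamma$ thus applies to $\widetilde W$. Since $rL=1$, it gives

$$
\pm T_k\le c_k\big(W+W[x]+(k+1)(2k+5)\Gamma\big). \tag{25}
$$

### E. Completing the estimate

Put $\theta=\sum_k\beta^kc_k$ and $\theta'=\sum_k\beta^kc_k(k+1)(2k+5)$. We have $2\mathrm e\beta<1/500$. The sequence $8k^2(k+1)(2k+5)$ starts at $112$ and grows by a factor less than $8$ at each step. Hence

$$
\theta'\le\frac{112}{492}<0.23,\qquad \theta\le\frac{\theta'}{14}<0.02 .
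$$

Multiply Eq. (25) by $\beta^k$, sum over $k$, and use Eq. (9). Both $|\langle\!\langle U\rangle\!\rangle|$ and $|\langle\!\langle V\rangle\!\rangle|$ are then at most

$$
\Xi=\theta\big(\langle\!\langle W\rangle\!\rangle+d/\beta\big)+\theta'\Gamma .
$$

Equation (11) gives $\langle\!\langle W\rangle\!\rangle\le\Xi$, so that $(1-\theta)\Xi\le\theta d/\beta+\theta'\Gamma$. Subtracting Eq. (11) from Eq. (15), we find

$$
\delta\le5d/\beta+2\Xi\le5.1\,d/\beta+0.47\,\Gamma .
$$

This holds for every admissible $W$ with $rL=1$, so we may replace $\delta$ on the left by $\Gamma$. Since $\Gamma$ is finite,

$$
\Gamma\le\frac{5.1\times3000}{0.53}\,d<Cd .
$$

This proves Theorem 4. ∎

## IV. Emergence of a common observable

### A. Derivation of the sum rule

Consider tuples of Hermitian operators with one entry on $A$ and one entry on $AR$ for each region of size at most $r$. We define two compact convex sets of such tuples:

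1. $\mathcal K$ is the convex hull of the tuples $\big(|y\rangle\langle y|,(|y\rangle\langle y|\otimes\tau_R)_R\big)$, with $y$ a unit vector and the $\tau_R$ arbitrary states.
2. $\mathcal D$ consists of the tuples $\big(0,(D_R)_R\big)$ such that $\|D_R\|_1\le\sum_{j\in R}u_j$ for some $u_j\ge0$ with $\sum_ju_j\le Cdr$.

Theorem 1(a) asserts that $\big(\rho_A,(\rho_{AR})_R\big)$ belongs to $\mathcal K+\mathcal D$. Suppose it does not. Then some linear functional is smaller on this tuple than its minimum over $\mathcal K+\mathcal D$. Write the functional as the trace pairing with $\big(Y,(w_RW_R)_R\big)$, where $w_R\ge0$ and $\|W_R\|=1$.

Adding a multiple of the identity to $Y$ preserves the separation. We may therefore assume that the minimum over $\mathcal K$ is zero, which gives Eq. (8). The minimum over $\mathcal D$ is

$$
-\max_u\sum_Rw_R\sum_{j\in R}u_j=-CdrL,\qquad L=\max_j\sum_{R\ni j}w_R .
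$$

Thus $W=Y+\sum_Rw_RW_R$ is $(r,L)$-admissible and satisfies $\mathrm{Tr}(\rho W)<-CdrL$. This contradicts Theorem 4 and proves part (a).

For part (b), apply part (a) to $\rho=(\mathrm{id}\otimes\Lambda)(|\Phi\rangle\langle\Phi|)$, where $\Phi=d^{-1/2}\sum_a|aa\rangle$. Its first marginal is $1/d$, so the operators $M_\alpha=d\,p_\alpha(|x_\alpha\rangle\langle x_\alpha|)^{\mathsf T}$ form a measurement. For this measurement, $\sigma_{AR}=(\mathrm{id}\otimes\mathcal E_R)(|\Phi\rangle\langle\Phi|)$.

Every pure state of reference and input has the form $(J\otimes1)\Phi$ with $\|J\|^2\le d$. Therefore

$$
\|\Lambda_R-\mathcal E_R\|_\diamond\le d\,\|\rho_{AR}-\sigma_{AR}\|_1, \tag{26}
$$

which completes the proof of Theorem 1. ∎

### B. The number of exceptional fragments

The first bound in Theorem 2 follows from Theorem 1(b) by taking $Q=\{j:u_j>\epsilon/r\}$.

For the second bound we enlarge the excluded set step by step, as in Ref. [7]. Let $\rho$ be the state just used, and put $\eta=\epsilon/d\le1$. Call $Q$ *good* if one ensemble achieves $\|\rho_{AR}-\sigma_{AR}\|_1\le\eta$ for all regions of size at most $r$ outside $Q$. By Eq. (26), it suffices to find a small good set.

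Suppose that no $Q$ with $|Q|\le(m-1)r$ is good. For each such $Q$, the minimax theorem supplies a probability distribution $\pi^Q$ on those regions, and Hermitian contractions $W_R^Q$, such that

$$
\sum_R\pi_R^Q\,\mathrm{Tr}\big[(\sigma_{AR}-\rho_{AR})W_R^Q\big]>\eta
$$

for all states of the form (2). Define $f_R^Q(y)=\lambda_{\min}(W_R^Q[y])-\mathrm{Tr}(\rho W_R^Q)$. Taking each $\tau_{R\alpha}$ to be a ground state of $W_R^Q[x_\alpha]$ gives

$$
\sum_\alpha p_\alpha\sum_R\pi_R^Qf_R^Q(x_\alpha)>\eta\qquad\text{for every ensemble for }\rho_A. \tag{27}
$$

Draw disjoint regions $R_1,\dots,R_m$ in succession, choosing $R_i$ from $\pi^Q$ with $Q=R_1\cup\dots\cup R_{i-1}$. Let $f_i$ be the function drawn at step $i$, and let $\hat f_i$ be its conditional mean given the earlier steps. By Eq. (27), every ensemble satisfies $\sum_\alpha p_\alpha\sum_i\hat f_i(x_\alpha)>m\eta$.

On the other hand, we may regard $R_1,\dots,R_m$ as single fragments and apply Theorem 1(a) with $r=1$. This gives an ensemble with $\sum_\alpha p_\alpha\sum_if_i(x_\alpha)\le Cd$. For every realization, therefore,

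$$
m\eta\le Cd+\max_{|y|=1}Z(y),\qquad Z=\sum_{i=1}^m(\hat f_i-f_i). \tag{28}
$$

Each $Z(y)$ has mean zero. Since $|f_i(y)-f_i(y')|\le2|y-y'|$ on the unit sphere, Azuma's inequality gives

$$
\Pr\big(|Z(y)-Z(y')|>z\big)\le2\exp\!\Big(-\frac{z^2}{32m|y-y'|^2}\Big).
$$

The sphere is covered by at most $(3/\gamma)^{2d}$ balls of radius $\gamma\le1$. Dudley's inequality [16] bounds the expected maximum of a centered process with such sub-Gaussian increments by its entropy integral:

$$
\mathbb E\max_yZ(y)\le O(\sqrt m)\int_0^1\sqrt{2d\ln(3/\gamma)}\,d\gamma=O(\sqrt{md}).
$$

Equation (28) now implies $m\le C'd/\eta^2$ for a universal $C'$. The supposition must therefore fail for $m=\lfloor C'd/\eta^2\rfloor+1$. Hence there is a good set with $|Q|\le C'dr/\eta^2=C'd^3r/\epsilon^2$, which proves Theorem 2. ∎

## V. States and evolutions that attain the bounds

### A. Entangled states

We use the familiar antisymmetric example (see, e.g., Ref. [10]). Let $A$ and $d-1$ fragments, each of dimension $d$, be in the totally antisymmetric state. The operator that swaps $A$ and $B_j$ has expectation $-1$, whereas its expectation in any separable state is nonnegative. Each of the $d-1$ trace-norm errors is therefore at least one.

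More generally, place the $d-1$ partners at random among $n\ge d-1$ fragments, and put the unused fragments in an additional orthogonal level. The swap, extended by zero on that level, has expectation $-(d-1)/n$. This gives an $n$-extendible state at distance at least $(d-1)/n$ from all separable states.

### B. Channels

The factor $d$ lost in Eq. (26) is also necessary. Let $h=\lfloor d/2\rfloor$, and choose orthonormal input vectors $|k\rangle$ and $|\tilde l\rangle$ with $1\le k,l\le h$. Fix $m\ge h$. Take $n=h^2m$ fragments, labeled $(k,l,i)$ with $1\le i\le m$, each having three levels $\perp$, $0$, and $1$.

Let $\Omega_k$ be the state in which the fragments with first label $k$ are in level $0$ and all others are in level $\perp$. Let $\chi_{kl}$ be the normalized equal superposition of the $m$ states obtained from $\Omega_k$ by raising one fragment $(k,l,i)$ to level $1$. Define a channel by the Kraus operators

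$$
J_k=|\Omega_k\rangle\langle k|+h^{-1/2}\sum_{l=1}^h|\chi_{kl}\rangle\langle\tilde l|,\qquad k=1,\dots,h. \tag{29}
$$

The sum $\sum_kJ_k^\dagger J_k$ is the identity on the chosen $2h$ dimensions. If $d$ is odd, one further Kraus operator sends the remaining basis vector to the state with all fragments in $\perp$. Like every channel, this one arises from a unitary evolution with an unobserved ancilla.

To test the fragment $(k,l,i)$, use the input $(|0\rangle|k\rangle+|1\rangle|\tilde l\rangle)/\sqrt2$, whose first factor is a reference qubit. The final state $\varrho$ of reference and fragment satisfies

$$
\langle00|\varrho|11\rangle=\frac1{2\sqrt{hm}},\qquad\langle01|\varrho|01\rangle=0,\qquad\langle10|\varrho|10\rangle\le\frac1{2h}.
$$

With $t=\sqrt{h/m}\le1$, consider the observable

$$
O=|01\rangle\langle01|+t^2|10\rangle\langle10|-t\big(|00\rangle\langle11|+|11\rangle\langle00|\big).
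$$

It has norm one. Its expectation in a product vector $\xi\otimes\zeta$ is at least $(|\xi_0\zeta_1|-t|\xi_1\zeta_0|)^2\ge0$. However,

$$
\mathrm{Tr}(\varrho O)\le\frac{t^2}{2h}-\frac t{\sqrt{hm}}=-\frac1{2m}.
$$

A channel of the form (1) always leaves reference and fragment in a separable state. Hence, for any collapse description,

$$
\|\Lambda_j-\mathcal E_j\|_\diamond\ge\frac1{2m}\quad\text{for every }j,\qquad\sum_j\|\Lambda_j-\mathcal E_j\|_\diamond\ge\frac{h^2}2. \tag{30}
$$

For $\epsilon<1/d$, let $m$ be the largest integer below $1/(2\epsilon)$. Then $m\ge h$ and $m\ge1/(4\epsilon)$, and every fragment must be excluded. Thus $|Q|\ge h^2/(4\epsilon)$ is necessary, which matches Theorem 2 for $r=1$.

### C. Overlapping regions

The two examples prove Theorem 3 for $r=1$. For $r\ge2$ we use Gottesman's theorem on quantum secret sharing [17]. Suppose a family of authorized sets of shares is closed under taking supersets and contains no two disjoint sets. Then a quantum system can be encoded into the shares so that each authorized set recovers it exactly.

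Label the shares by the edges of the complete graph on $r+1$ vertices. Call the $r$ edges at a vertex a star, and authorize the sets that contain a star. Any two stars intersect, so the theorem applies. Encode each fragment $B_j$ of the preceding examples in this way, and regard the shares as the new fragments.

Let $\epsilon_j$ be the lower bound found above for $B_j$. Decoding preserves the forms (1) and (2) and does not increase distances. Each star belonging to $B_j$ therefore has error at least $\epsilon_j$. Since each share lies in exactly two stars, summing over all stars gives

$$
2\sum_{\text{shares }i}u_i\ge(r+1)\sum_j\epsilon_j .
$$

Here $\sum_j\epsilon_j$ equals $d-1$ for the state and $h^2/2$ for the channel. This proves Theorem 3. ∎

## VI. Discussion and outlook

We have determined, up to a constant factor, how much total departure from collapse a unitary evolution can display to observers confined to small parts of the environment. The result requires no interaction model, decoherence rate, or orthogonality of environmental states.

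It applies in particular to the chain of object, photons, and neurons considered in Ref. [3]. For a superposition of two alternatives and $n=10^{11}$ neurons regarded as fragments, Eq. (5) bounds the mean single-neuron error by $1.2\times10^{-6}$, whatever the intervening dynamics.

The physical claim has three limits:

1. The measurement in Eq. (1) is selected by the dynamics and may depend on time. It need not be projective, nor coincide with the localization postulated by a particular collapse model. Tests of such models remain meaningful, as do interference experiments that control a large part of the environment.
2. The fragments are not guaranteed to hold readable records of the outcome. As noted in Ref. [4], that property depends on the interaction. For $r>1$, as in Ref. [7], the states $\tau_{R\alpha}$ are also not required to be marginals of one global state.
3. The operational meaning of our norms presupposes Born's rule. The theorems neither derive that rule nor account for subjective experience.

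Several quantitative questions remain. Our constant is large, so the earlier bounds can be numerically smaller for small $d$ and moderate $\epsilon$. Although the sum rules are optimal, we have not determined the optimal size of the excluded set for $\epsilon\gg1/d$ or for growing $r$. Finally, a version in which an energy constraint replaces the dimension $d$ would bring the sum rule to bear on the motion of large molecules and other continuous systems.
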